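\documentclass[10pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\tM}{\tilde{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorema}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

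\begin{document}

\title{Geometric quantization and rigidity of Hamiltonian actions of Kazhdan groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We quantize symplectic actions of discrete groups without using an invariant polarization, and we study the quantum reduction of the resulting approximate representations. We deduce that every Hamiltonian action of a group with Kazhdan's property (T) on a closed symplectically aspherical manifold is finite, provided that the fundamental group of the manifold has the Haagerup property. There is no restriction on the dimension. We then turn to actions that preserve a measurable polarization or, more generally, a measurable metric. We prove that every smooth area-preserving action of a Kazhdan group on a closed surface is finite, and we obtain the finiteness statement of Zimmer's conjecture for volume-preserving actions of lattices in all simple linear Lie groups of higher rank.
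\\
\\
\textsc{\footnotesize{Keywords: Hamiltonian action, prequantization, geometric quantization, polarization, property (T), Zimmer's conjecture.}}\\
\\
{\small\textit{2020 Mathematics Subject Classification}. Primary: 53D50, 22D55, 37C85. Secondary: 22E40, 58H05.}
\end{abstract}
\newpage
\tableofcontents

\section*{Introduction}
This paper is about the Hamiltonian actions that lie outside the usual reach of geometric quantization, namely those for which no invariant polarization is given. We show that for groups with Kazhdan's property (T) the quantization of such an action still carries exact information, and that this information often forces the action to be finite.

Bos \cite{Bos} constructs representations of a Lie algebroid or Lie groupoid by quantizing a Hamiltonian action on a bundle of compact symplectic manifolds. He assumes that the fibers carry an invariant K\"ahler structure, and his theorem on reduction assumes that the groupoid is proper. The basic non-proper example is the fundamental groupoid of a manifold $B$, which is also the example on which his orbit method breaks down. A Hamiltonian action of this groupoid with fiber $(M,\omega)$ has a monodromy $\pi_1(B)\to\Symp(M,\omega)$, and every homomorphism occurs. To know how far the quantization procedure reaches, one therefore has to know which symplectic actions of a discrete group preserve a compatible complex structure.

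A discrete group $\Gamma$ is a Kazhdan group if every unitary representation with almost invariant vectors has a non-zero invariant vector (cf.\ \cite{BHV}). Lattices in simple Lie groups of higher rank are examples, and so are many hyperbolic groups. Property (T) will take over the r\^ole of properness in quantum reduction. At the opposite extreme, a group has the Haagerup property if it acts properly by affine isometries on a Hilbert space (cf.\ \cite{CCJJV}). Amenable groups, surface groups, closed subgroups of $SO(n,1)$ and $SU(n,1)$, and products of these have this property. We call an action finite if it factors through a finite group. A symplectic manifold is symplectically aspherical if $[\omega]$ and $c_1$ vanish on $\pi_2$.

We describe the contents. Section 1 relates actions of fundamental groupoids to actions of groups and collects some known consequences of property (T). In Section 2 we prequantize on the universal cover, where the level $t=1/\hbar$ is allowed to be any real number. In Section 3 we quantize. The result is a representation only up to an error that vanishes as $t\to\infty$. Property (T) makes the existence of almost invariant vectors a discrete condition, and we transport this condition from a very large level down to a fixed one. This gives

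\begin{theorema}(cf.\ Theorem \ref{main})
Let $(M,\omega)$ be a closed connected symplectically aspherical manifold whose fundamental group has the Haagerup property. If a Kazhdan group acts on $M$ by symplectomorphisms, with finite image in $\Out(\pi_1(M))$, then the action is finite. In particular, $\Ham(M,\omega)$ has no infinite Kazhdan subgroup.
\end{theorema}

In Section 4 we drop the topological hypotheses and assume instead that there is an invariant measurable polarization. Only the associated measurable metric is used there, so the results are not confined to symplectic actions.

\begin{theorema}(cf.\ Theorem \ref{meas})
Let a Kazhdan group $\Gamma$ act by $C^2$-diffeomorphisms on a closed connected $n$-manifold, preserving a Borel probability measure and a measurable Riemannian metric. Then either the action is finite, or a subgroup of finite index in $\Gamma$ maps densely into a compact connected simple Lie group that has a proper closed subgroup of codimension at most $n$.
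\end{theorema}

\begin{theorema}(cf.\ Corollaries \ref{surf} and \ref{zim})
Every area-preserving $C^2$-action of a Kazhdan group on a closed connected surface is finite. Every volume-preserving $C^2$-action of a lattice in a simple linear Lie group of real rank at least two, on a closed connected manifold of dimension below the bound in Zimmer's conjecture, is finite.
\end{theorema}

These statements belong to Zimmer's program \cite{Zim2}. The closest predecessor of the first is the theorem of Polterovich \cite{Pol} that a non-uniform irreducible lattice of higher rank has only finite Hamiltonian actions on a closed manifold with $\pi_2=0$. His proof, like that of Franks and Handel \cite{FH} for area-preserving actions on surfaces, relies on unipotent elements, which uniform lattices lack. Brown, Fisher and Hurtado \cite{BFH1,BFH2} proved Zimmer's conjecture in dimensions bounded in terms of the real root system. Their bound is the conjectured one for $SL(n,\RR)$ and $Sp(2n,\RR)$, but not in general. Further cases are due to An, Brown and Zhang \cite{ABZ}. For arbitrary Kazhdan groups, Zimmer \cite{Zim3} showed that a volume-preserving action with an invariant measurable metric is measurably the action of a compact group. Fisher and Silberman \cite{FS} used this to treat groups without finite quotients. The new point in the second theorem is that the compact group has no small subgroups, so that profinite actions are excluded.

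Several of our tools have known sources. Quantization by symplectic spinors goes back to Kostant \cite{Kos} and to Boutet de Monvel and Guillemin \cite{BG}. That the metaplectic correction makes the quantization of symplectomorphisms asymptotically multiplicative is in Charles \cite{Cha}, and Charles and Polterovich \cite{CP} obtained constraints on Hamiltonian actions by combining asymptotic representations with stability theorems. We need no stability assumption. The continuous variation of the level on the universal cover is a device of Gromov \cite{Gro}. The persistence of the spectral gap for approximate representations is familiar from Ozawa \cite{Oza}. In Section 4 we compare an equivariant map on a compact group with its small right translates, as Ioana \cite{Ioa} and Furman \cite{Fur} do for cocycles.

We do not know whether the Haagerup property can be removed from the first theorem. In the second alternative of the second theorem we do not prove that there is a smooth invariant metric.

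\section{Hamiltonian actions of Kazhdan groups}
\subsection{Actions of fundamental groupoids.}
In this section we explain what our results say about Hamiltonian actions in the sense of \cite{Bos}.

Let $J:E\to B$ be a fiber bundle over a connected manifold, with closed connected fiber $M$. Let $\tilde\omega$ be a closed 2-form on $E$ that is symplectic on the fibers. An action of the Lie algebroid $TB$ on $J$ is a flat connection, and it integrates to an action of the fundamental groupoid of $B$. If the action is Hamiltonian, then parallel transport is symplectic. Hence there is a \textbf{monodromy} homomorphism
\[\Gamma:=\pi_1(B)\to\Symp(M,\omega).\]
Conversely, for any such homomorphism $\omega$ induces a closed form on $\tilde B\times_\Gamma M$, and the action of $TB$ on this bundle is Hamiltonian with momentum map zero.

An invariant family of compatible almost complex structures on the fibers is the same as a $\Gamma$-invariant compatible almost complex structure on $M$. One exists whenever the monodromy is finite. So, for $\pi_1(B)$ a Kazhdan group, its existence is automatic in the situations of Theorem \ref{main} and Corollary \ref{surf}. In these situations the flat bundle even becomes trivial on a finite cover of $B$.

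\begin{example}
The group $SO(5)$ has dense subgroups that are Kazhdan as discrete groups. They act in a Hamiltonian fashion on the coadjoint orbits. So the asphericity in Theorem \ref{main} and the second alternative in Theorem \ref{meas} cannot be omitted.
\end{example}
\begin{example}
For $d\geq2$ the Kazhdan group $Sp(2d,\ZZ)$ acts symplectically on $\RR^{2d}/\ZZ^{2d}$ and preserves no compatible almost complex structure. So Theorem \ref{main} needs a condition on the image in $\Out(\pi_1(M))$.
\end{example}

\subsection{Some consequences of property (T).}
The material in this section is known. We include the short proofs of the forms that we need.

Throughout, $\Gamma$ is a discrete Kazhdan group. It is finitely generated and has finite abelianization, and its subgroups of finite index are Kazhdan. We fix a finite symmetric generating set $\Sigma$ containing $1$. There is a constant $\kappa\in(0,\frac12)$ such that
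\begin{equation}\label{gap}
\sum_{s\in\Sigma}\|s\psi-\psi\|^2\geq2\kappa\|\psi\|^2
\end{equation}
for every vector $\psi$ in a unitary representation that is orthogonal to the invariant vectors.

For each $N$ there are only finitely many irreducible unitary representations of $\Gamma$ of dimension at most $N$, and each of them is cut out by a central projection in $C^*(\Gamma)$ (cf.\ \cite{Wan} and \cite[Section 17.2]{BO}). We denote the sum of these projections by $z_N$. In every unitary representation, $z_N$ projects onto the closed span of the subrepresentations of dimension at most $N$. The algebra $z_NC^*(\Gamma)$ is finite-dimensional.

\begin{lemma}\label{thurston}
Suppose $\Gamma$ acts by $C^1$-diffeomorphisms on a connected manifold. The action is finite in each of the following cases:
\begin{enumerate}
\item[(a)] some point of the frame bundle has a finite orbit;
\item[(b)] the points with a finite orbit form a set of positive volume.
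\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\Gamma_0$ be the stabilizer of the frame. The set of points that $\Gamma_0$ fixes with trivial derivative is closed and non-empty. Thurston's stability theorem \cite{Thu} says that a finitely generated group without non-zero homomorphisms to $\RR$ acts trivially near such a point. So the set is open too, and $\Gamma_0$ acts trivially.

(b) There are countably many subgroups of finite index, so one of them fixes a set of positive volume. At a density point of this set its derivative is trivial, and (a) applies.
\end{proof}

\begin{lemma}\label{central}
Every central extension $E\to\Gamma$ of abstract groups contains a Kazhdan subgroup whose image in $\Gamma$ has finite index.
\end{lemma}
\begin{proof}
We may assume that $E$ is finitely generated. Since $\Gamma^{\mathrm{ab}}$ is finite, there are elements of the kernel of $E\to\Gamma$ whose images form a basis of $E^{\mathrm{ab}}\otimes\QQ$. Let $Z$ be the group they generate. Then $E/Z$ is a central extension of $\Gamma$ with finite abelianization, and hence is Kazhdan by \cite[Theorem 1.7.11]{BHV}. The kernel of $E\to E^{\mathrm{ab}}\otimes\QQ$ embeds in $E/Z$ with finite index, so it has the required properties.
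\end{proof}

The next lemma is a variant of Zimmer's theorem on cocycles of Kazhdan groups \cite{Zim1}.

\begin{lemma}\label{cocycle}
Let $P\to M$ be a principal bundle over a closed manifold. Suppose that its structure group $\Lambda$ is a second countable Lie group, possibly discrete, with the Haagerup property. If $\Gamma$ acts on $P$ by continuous bundle automorphisms, then every invariant probability measure $\mu$ on $M$ is the image of an invariant probability measure on $P$.
\end{lemma}
\begin{proof}
Let $\Lambda$ act properly by affine isometries on a separable Hilbert space $\HH$. Consider the Borel maps $\beta:P\to\HH$ with $\beta(p\gamma)=\gamma^{-1}\beta(p)$ for $\gamma\in\Lambda$. Let $\beta_0$ be the one that vanishes on a chosen Borel section with relatively compact image. The maps at finite $L^2(\mu)$-distance from $\beta_0$ form an affine Hilbert space. The group $\Gamma$ acts isometrically on it, since $\|\beta_0\circ g-\beta_0\|$ is bounded for each $g$. By property (T) there is a fixed point $\beta$ (cf.\ \cite[Theorem 2.12.4]{BHV}).

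On each fiber the function $\|\beta\|$ is continuous and proper. The set where it is less than its minimum plus one is therefore open, non-empty and relatively compact. Take normalized left Haar measure on this set, and integrate over $\mu$.
\end{proof}

\section{Prequantization on the universal cover}
In Sections 2 and 3, $(M,\omega)$ is a closed connected symplectically aspherical manifold of dimension $2d$, and $\Lambda:=\pi_1(M)$ has the Haagerup property. The Kazhdan group $\Gamma$ acts on $M$ by symplectomorphisms, with finite image in $\Out(\Lambda)$. We fix a compatible almost complex structure on $M$, which need not be invariant. We lift the associated metric to the universal cover $\tM$. Its volume is the Liouville measure.

\subsection{Prequantization representations.}\label{preq}
In this section we lift the action to the prequantum line bundles of all real levels at once.

By the Hurewicz theorem $\omega=d\alpha$ on $\tM$, and $\tM$ has a metaplectic structure. This structure is unique up to isomorphism. For a symplectomorphism $g$ of $\tM$, an \textbf{action function} is a real function $S_g$ with $dS_g=g^*\alpha-\alpha$.

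Our aim is to prove that the action is finite. So we may replace $\Gamma$ by any Kazhdan group that maps onto a subgroup of finite index. We first arrange that the image in $\Out(\Lambda)$ is trivial. We then apply Lemma \ref{central} to three central extensions in turn:
\begin{enumerate}
\item the lifts to $\tM$ that commute with $\Lambda$, an extension by the center of $\Lambda$;
\item the pairs $(g,S_g)$, with product given by $S_{gh}=S_g\circ h+S_h$, an extension by $\RR$;
\item the lifts to the metaplectic frame bundle, an extension by $\ZZ/2$.
\end{enumerate}
From now on $\Gamma$ acts on $\tM$ and on its metaplectic frame bundle, the action on $\tM$ commutes with $\Lambda$, and the action functions satisfy $S_{gh}=S_g\circ h+S_h$. The set $\Sigma$ and the constant $\kappa$ refer to this new group.

\begin{definition}
The \textbf{prequantization representation} of level $t\geq1$ is the unitary representation of $\Gamma$ on $L^2(\tM)$ given by
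\[(U_t(g)\psi)(gx):=e^{-itS_g(x)}\psi(x).\]
\end{definition}

For each $\gamma\in\Lambda$ we choose an action function too, and define $U_t(\gamma)$ by the same formula. The commutator of $(g,S_g)$ and $(\gamma,S_\gamma)$ is a real constant. It depends additively on $g\in\Gamma$, so it vanishes. Hence $U_t(\gamma)$ commutes with $U_t(\Gamma)$.

If $x,y\in\tM$ are closer than the injectivity radius, we write $\tau(x,y)$ for the integral of $\alpha$ along the shortest geodesic from $x$ to $y$. For tangent vectors $u,v$ at $x$ of small length at most $\ell$, and $y=\exp_xu$, $z=\exp_xv$, Stokes' theorem gives
\begin{align}
\tau(x,y)+\tau(y,z)-\tau(x,z)&=\tfrac12\omega(u,v)+O(\ell^3),\label{triangle}\\
\tau(gx,gy)-\tau(x,y)&=S_g(y)-S_g(x)+O(\ell^3).\label{covar}
\end{align}
For fixed $g\in\Gamma$ the errors are uniform in $x$, because they are integrals of $\omega$ that can be computed on $M$. For $g\in\Lambda$ the second formula holds without error.

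\subsection{Almost invariant partitions of unity.}
The action functions are in general unbounded, so $U_t(g)$ is not norm continuous in $t$. In this section we construct the cut-off functions that will repair this.

\begin{lemma}\label{partition}
\begin{enumerate}
\item[(a)] There is a $\Gamma$-invariant Borel set $X\subset\tM$ of finite positive volume.
\item[(b)] Let $\mu$ be a $\Gamma$-invariant probability measure on $M$, let $\tilde\mu$ be its $\Lambda$-invariant lift, and let $\eps>0$. There is a non-negative $\phi\in C_c(\tM)$ with
\[\sum_{\gamma\in\Lambda}\phi(\gamma^{-1}x)^2=1\quad(x\in\tM),\qquad
\sum_{s\in\Sigma}\|\phi\circ s^{-1}-\phi\|^2_{L^2(\tilde\mu)}<\eps.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma \ref{cocycle} gives an invariant probability measure on $\tM$ over $\mu$. It has the form $\phi_0^2\tilde\mu$, where $\phi_0\geq0$ is $\Gamma$-invariant and $\sum_\gamma\phi_0(\gamma^{-1}x)^2=1$ almost everywhere. For (a), let $\mu$ be the normalized volume and take $X=\{\phi_0>c\}$ with $c>0$ small.

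For (b), approximate $\phi_0$ in $L^2(\tilde\mu)$ by a non-negative $\phi_1\in C_c(\tM)$ that is positive somewhere on each $\Lambda$-orbit. Divide $\phi_1$ by $(\sum_\gamma\phi_1(\gamma^{-1}x)^2)^{1/2}$. On each $\Lambda$-orbit this at most doubles the $\ell^2$-distance to $\phi_0$.
\end{proof}

\begin{remark}
The Haagerup property of $\pi_1(M)$ is used only in this lemma.
\end{remark}

\section{Quantization and quantum reduction}
\subsection{Quantization without an invariant polarization.}
In this section we cut the prequantization down to the size of a quantization. We only need a calculus of leading terms. The Hilbert--Schmidt norm is denoted by $\|\cdot\|_2$.

\begin{definition}
A \textbf{symbol} is a function $a(x,v)$ on $T\tM$ that is uniformly continuous on each disc bundle $\{|v|\leq R\}$ and satisfies $|a(x,v)|\leq Ce^{-c|v|^2}$ for some $C,c>0$. A family $(K_t)_{t\geq1}$ of integral operators on $L^2(\tM)$ \textbf{has symbol} $a$ if
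\[|K_t(x,y)|\leq Ct^de^{-ct\dist(x,y)^2}\]
for some $C,c>0$, and if, with $y=\exp_x(v/\sqrt t)$,
\[t^{-d}e^{-it\tau(x,y)}K_t(x,y)\to a(x,v)\qquad(t\to\infty)\]
uniformly on each disc bundle.
\end{definition}

Every symbol occurs. Fix $r_0>0$ below the injectivity radius, and let $\Op_t(a)$ have the kernel
\[t^de^{it\tau(x,y)}a(x,\sqrt t\exp_x^{-1}y)\]
for $\dist(x,y)<r_0$ and zero elsewhere. We define operations on symbols by
\begin{align*}
(a\,\natural\,b)(x,v)&:=\int_{T_x\tM}a(x,u)\,b(x,v-u)\,e^{i\omega(u,v)/2}\,du,\\
a^*(x,v)&:=\overline{a(x,-v)},\qquad (g_*a)(gx,Tg\,v):=a(x,v).
\end{align*}

\begin{lemma}\label{calc}
Suppose $K_t$ and $L_t$ have symbols $a$ and $b$.
\begin{enumerate}
\item[(a)] The families $K_tL_t$, $K_t^*$ and $U_t(g)K_tU_t(g)^{-1}$ have symbols $a\,\natural\,b$, $a^*$ and $g_*a$.
\item[(b)] The norm $\|K_t\|$ is bounded, and it tends to zero if $a=0$.
\item[(c)] $\|K_tf-fK_t\|\to0$ for every bounded uniformly continuous function $f$. The function may take values in a Hilbert space.
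\item[(d)] If $K_t(x,y)=0$ for $x$ outside a fixed compact set, then $t^{-d}\|K_t\|_2^2\to\int_{T\tM}|a|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The volume of balls in $\tM$ grows at most exponentially. Hence $\int t^de^{-ct\dist(x,y)^2}dy$ is bounded, and the contribution of $\{\dist(x,y)\geq R/\sqrt t\}$ tends to zero as $R\to\infty$, uniformly in $x$ and $t$. Schur's test now gives (b) and (c). The substitution $y=\exp_x(v/\sqrt t)$ gives (d).

In (a), the Gaussian bound for the product follows from
\[\dist(x,y)^2+\dist(y,z)^2\geq\tfrac14\dist(x,z)^2+\tfrac12\dist(x,y)^2.\]
To find its symbol, put $y=\exp_x(u/\sqrt t)$ and $z=\exp_x(v/\sqrt t)$. For bounded $u$ and $v$, the distance in $T\tM$ between $(y,\sqrt t\exp_y^{-1}z)$ and $(x,v-u)$ tends to zero uniformly, and \eqref{triangle} supplies the phase. The formula for the adjoint follows from $\tau(y,x)=-\tau(x,y)$. The statement about conjugation follows from \eqref{covar} and the fact that $g$ is bi-Lipschitz.
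\end{proof}

Let $\FF\to\tM$ be the Hilbert bundle associated to the metaplectic frame bundle and the metaplectic representation (cf.\ \cite{Kos}, \cite{Fol}). Each fiber $\FF_x$ carries Weyl operators $W(v)$, for $v\in T_x\tM$, with
\[W(u)W(v)=e^{i\omega(u,v)/2}W(u+v).\]
The group $\Gamma$ acts unitarily on $\FF$, and $gW(v)g^{-1}=W(Tg\,v)$. The map $a\mapsto\int a(x,v)W(v)\,dv$ is injective. It turns $\natural$, $*$ and $g_*$ into product, adjoint and conjugation by $g$. For unit vectors $\xi,\xi'\in\FF_x$, the rank one operator $|\xi\rangle\langle\xi'|$ that sends $\xi'$ to $\xi$ corresponds to the function $(2\pi)^{-d}\langle W(-v)\xi,\xi'\rangle$. The square of the $L^2$-norm of this function is $(2\pi)^{-d}$.

We need a unit section of $\FF$. Cover $M$ by balls $B_1,\dots,B_k$, and choose smooth functions $\chi_i$ supported in $B_i$ with $\sum\chi_i^2=1$. Choose a unitary frame field on each $B_i$, and lift it to a metaplectic frame field on each component of the preimage of $B_i$. Let $\Omega_i$ be the section given in these frames by a fixed normalized Hermite function of degree $i$. Unitary changes of frame preserve the degree, so the $\Omega_i$ are mutually orthogonal. Hence
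\[\Omega:=\sum_i\chi_i\Omega_i\]
is a unit section. For $g\in\Gamma$ put $(g\Omega)(x):=g\cdot\Omega(g^{-1}x)$, and let $w_g$ be the function on $T\tM$ that corresponds to $|\Omega\rangle\langle g\Omega|$.

In the variable $v$, the function $w_g$ is a polynomial times a Gaussian. On each component above there were only two choices of lift. So, for fixed $g$, the translates $\gamma_*w_g$ with $\gamma\in\Lambda$ have only finitely many different restrictions over any compact subset of $\tM$. It follows that $w_g$ is a symbol. By construction,
\begin{equation}\label{wcocycle}
w_g\,\natural\,g_*w_h=w_{gh},\qquad g^{-1}_*(w_g^*)=w_{g^{-1}}.
\end{equation}

\begin{definition}
The \textbf{quantization} of $g\in\Gamma$ at level $t$ is the operator
\[V_t(g):=\Op_t(w_g)\,U_t(g).\]
The \textbf{quantization} of a function $f\in C_c(\tM)$ is $T_t(f):=(2\pi/t)^{d/2}fV_t(1)$.
\end{definition}

The operator $V_t(1)$ is asymptotically a projection, and its range plays the r\^ole of the space of polarized sections. For $\gamma\in\Lambda$ we put
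\[V^\gamma_t(g):=U_t(\gamma)^{-1}V_t(g)U_t(\gamma)=\Op_t(\gamma^{-1}_*w_g)\,U_t(g).\]

\begin{proposition}\label{quant}
Let $g,h\in\Gamma$. The following hold as $t\to\infty$.
\begin{enumerate}
\item[(a)] $\|V_t(g)V_t(h)-V_t(gh)\|\to0$, $\|V_t(g)^*-V_t(g^{-1})\|\to0$ and $\limsup\|V_t(g)\|\leq1$.
\item[(b)] $\|V_t(g)f-(f\circ g^{-1})V_t(g)\|\to0$ for $f$ as in Lemma \ref{calc}(c).
\item[(c)] For $f\in C_c(\tM)$ one has $\|T_t(f)\|_2\to\|f\|_{L^2}$, $\|T_t(f)^*-T_t(\bar f)\|_2\to0$ and
\[\|V_t(g)T_t(f)V_t(g)^*-T_t(f\circ g^{-1})\|_2\to0.\]
\item[(d)] For each compact $D\subset\tM$ there is a constant $C$ such that
\[\|(V^\gamma_{t'}(g)-V^\gamma_t(g))1_D\|\leq C|t'-t|+o(1),\]
uniformly for $\gamma\in\Lambda$ and $|t'-t|\leq1$.
\end{enumerate}
Moreover, $\sup_\gamma\|V_t^\gamma(1)1_D\|_2$ is finite for each fixed $t$ and each compact $D$.
\end{proposition}
\begin{proof}
The first two statements of (a) follow from \eqref{wcocycle} and Lemma \ref{calc}. They imply that $V_t(g)^*V_t(g)$ is asymptotically a projection, which gives the third. Part (b) is Lemma \ref{calc}(c). For (c), note that $fV_t(1)$ has symbol $fw_1$, its adjoint has symbol $\bar fw_1$, and $V_t(g)fV_t(1)V_t(g)^*$ has symbol $(f\circ g^{-1})w_1$. Now apply Lemma \ref{calc}(d).

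For (d), we have $\|(U_{t'}(g)-U_t(g))1_D\|\leq|t'-t|\sup_D|S_g|$. For a symbol $a$, the family $(\Op_{t'}(a)-\Op_t(a))1_{gD}$ has symbol zero whenever $t'-t$ stays bounded. Indeed, $t'/t\to1$, and $\tau(x,y)=O(\dist(x,y))$ on compact sets. Only finitely many restrictions of the symbols $a=\gamma_*^{-1}w_g$ occur here, so the estimate is uniform in $\gamma$. The last assertion holds because the kernels are uniformly bounded and supported in a fixed compact set.
\end{proof}

\subsection{Quantum reduction of approximate representations.}
The quantum reduction of a representation is its space of invariant vectors. In this section we show that it still makes sense to ask whether the quantum reduction of an approximate representation is zero. We also show that, for the quantization, a non-zero reduction can be detected on a compact set.

\begin{definition}
An \textbf{$\eta$-representation} is a map $R$ from $\Gamma$ to the bounded operators on a Hilbert space such that
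\[\|R(g)\|\leq1+\eta,\quad\|R(g)R(h)-R(gh)\|\leq\eta,\quad\|R(g)^*-R(g^{-1})\|\leq\eta\]
for all $g,h$ of word length at most $1/\eta$. The \textbf{energy} of a vector $\psi$ is $\sum_{s\in\Sigma}\|R(s)\psi-\psi\|^2$. We write $\lambda(R)$ for the infimum of the energy over all unit vectors.
\end{definition}

We do not require that $R(1)=1$. A map that is an $\eta$-representation for every $\eta>0$ is the direct sum of a unitary representation and a zero map. We simply call such a map a representation; it extends to $C^*(\Gamma)$. For small $\eta$, the tensor product of two $\eta$-representations is a $9\eta$-representation. By Proposition \ref{quant}(a), $V_t$ is an $\eta$-representation for all sufficiently large $t$.

\begin{lemma}\label{dichotomy}
For every $\delta\in(0,\kappa)$ there is an $\eta>0$ such that every $\eta$-representation $R$ satisfies $\lambda(R)<\delta$ or $\lambda(R)>\kappa$.
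\end{lemma}
\begin{proof}
Otherwise there are $\eta_j$-representations $R_j$ on spaces $H_j$, with $\eta_j\to0$ and $\lambda(R_j)\to\lambda\in[\delta,\kappa]$. They define a representation $R$ in the $C^*$-algebra $\prod B(H_j)/\bigoplus B(H_j)$, and $\lambda$ lies in the spectrum of $\sum_s(R(s)-1)^*(R(s)-1)$. By \eqref{gap} this spectrum does not meet $(0,2\kappa)$.
\end{proof}

\begin{lemma}\label{local}
For every $\eps>0$ there are a $\delta\in(0,\kappa)$ and a compact set $D\subset\tM$ with the following property. Suppose $\sigma$ is a $\delta$-representation on $H$, $t\geq1/\delta$ and $\lambda(\sigma\otimes V_t)<\delta$. Then, for some $\gamma\in\Lambda$, there is a unit vector in $H\otimes L^2(D)$ whose energy for $\sigma\otimes V_t^\gamma$ is less than $\eps$.
\end{lemma}
\begin{proof}
Suppose not. Take counterexamples $(\sigma_j,t_j)$ for a sequence $\delta_j\to0$ and an exhaustion of $\tM$ by closed balls $D_j$. Put $R_j:=\sigma_j\otimes V_{t_j}$, and choose unit vectors $\psi_j$ whose energy for $R_j$ tends to zero. After passing to a subsequence, the states $f\mapsto\langle f\psi_j,\psi_j\rangle$ on $C(M)$ converge to a probability measure $\mu$. For $s\in\Sigma$, both $R_j(s)\psi_j-\psi_j$ and $R_j(s)^*\psi_j-\psi_j$ tend to zero. So Proposition \ref{quant}(b) gives
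\[\langle f\psi_j,\psi_j\rangle=\langle R_j(s)f\psi_j,\psi_j\rangle+o(1)=\langle(f\circ s^{-1})\psi_j,\psi_j\rangle+o(1).\]
Hence $\mu$ is invariant.

Choose $\phi$ for $\mu$ and $\eps$ as in Lemma \ref{partition}(b), and put $\Phi(x):=(\phi(\gamma^{-1}x))_{\gamma\in\Lambda}$. This is a uniformly continuous function with values in the unit sphere of $\ell^2(\Lambda)$. Let $\Gamma$ act trivially on $\ell^2(\Lambda)$. Again by Proposition \ref{quant}(b),
\[R_j(s)\Phi\psi_j-\Phi\psi_j=(\Phi\circ s^{-1}-\Phi)\psi_j+o(1).\]
Since $s$ commutes with $\Lambda$, the function $\|\Phi\circ s^{-1}-\Phi\|^2$ descends to a continuous function on $M$. Its integral over $\mu$ is $\|\phi\circ s^{-1}-\phi\|^2_{L^2(\tilde\mu)}$. So the unit vector $\Phi\psi_j$ has energy less than $\eps$ for large $j$.

Both its energy and the square of its norm are sums over the components $(\phi\circ\gamma^{-1})\psi_j$. Therefore some non-zero component has energy less than $\eps$ after normalization. Applying $U_{t_j}(\gamma)^{-1}$ to it, we get a vector supported in $\supp\phi$ with the same energy for $\sigma_j\otimes V^\gamma_{t_j}$. This is a contradiction once $D_j$ contains $\supp\phi$.
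\end{proof}

\subsection{Changing the level.}
In this section we prove that whatever occurs in the quantization at large levels has a constituent of bounded dimension.

We fix a free ultrafilter on the positive integers. If $\sigma_j$ are $\eta_j$-representations with $\eta_j\to0$, then their ultraproduct $\sigma_\infty$ is a representation on the ultraproduct of the Hilbert spaces.

\begin{proposition}\label{key}
There is an integer $N$ with the following property. Suppose $\sigma_j$ are $\eta_j$-representations, $\eta_j\to0$ and $t_j\to\infty$. If $\lambda(\sigma_j\otimes V_{t_j})\to0$ along the ultrafilter, then $\sigma_\infty$ contains a non-zero unitary representation of dimension at most $N$.
\end{proposition}
\begin{proof}
Fix a small $\eps>0$. How small it must be depends only on $\kappa$ and $|\Sigma|$, and so do all implied constants below. Take $\delta$ and $D$ from Lemma \ref{local}. Choose $\eta\leq\min(\delta,\eps)$ so small that the alternative of Lemma \ref{dichotomy} holds for tensor products of two $\eta$-representations. By Proposition \ref{quant} there are $t_0\geq1/\delta$ and $c>0$ such that $V_t$ is an $\eta$-representation for $t\geq t_0$, and
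\begin{equation}\label{step}
\|(V^\gamma_{t'}(s)-V^\gamma_t(s))1_D\|\leq\eps
\end{equation}
for all $\gamma\in\Lambda$, $s\in\Sigma$ and $t,t'\geq t_0$ with $|t'-t|\leq c$.

First we lower the level. Let $\sigma$ be an $\eta$-representation with $\lambda(\sigma\otimes V_t)<\delta$, and let $t,t'$ be as in \eqref{step}. The vector supplied by Lemma \ref{local} has energy $O(\eps)$ for $\sigma\otimes V^\gamma_{t'}$. Hence
\[\lambda(\sigma\otimes V_{t'})=\lambda(\sigma\otimes V^\gamma_{t'})<\kappa.\]
Lemma \ref{dichotomy} improves this to $\lambda(\sigma\otimes V_{t'})<\delta$. So the step can be repeated any number of times without loss. We conclude that $\lambda(\sigma_j\otimes V_{t_0})<\delta$ for all $j$ in a set belonging to the ultrafilter. For these $j$, Lemma \ref{local} gives elements $\gamma_j$ and unit vectors $\psi_j\in H_j\otimes L^2(D)$ of energy less than $\eps$ for $\sigma_j\otimes V_j'$, where $V'_j:=V^{\gamma_j}_{t_0}$.

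Next we bound the rank. The Hilbert--Schmidt norms of the operators $V^\gamma_{t_0}(1)1_D$ are bounded. So there is an $N_0$, independent of the $\sigma_j$, such that each of these operators is within $\eps$ in operator norm of an operator of rank at most $N_0$. Since $1\in\Sigma$, the vector $\psi_j$ is within $O(\sqrt\eps)$ of a unit vector $\psi'_j$ that is a sum of $N_0$ elementary tensors. Define a positive operator $\varrho_j$ on $H_j$ by
\[\tr(\varrho_jB)=\langle(B\otimes1)\psi_j',\psi_j'\rangle.\]
It has trace one and rank at most $N_0$. Up to errors $O(\sqrt\eps)$, the vector $\psi_j'$ is fixed by $\sigma_j(s)\otimes V'_j(s)$ for all $s\in\Sigma$. Taking $s=1$, we see that it is fixed up to such errors by $1\otimes V'_j(1)$, and hence by $1\otimes V'_j(s)^*V'_j(s)$. Therefore
\[\tr(\varrho_jB)=\tr\bigl(\varrho_j\,\sigma_j(s)^*B\,\sigma_j(s)\bigr)+O(\sqrt\eps)\|B\|.\]
In other words, $\sigma_j(s)\varrho_j\sigma_j(s)^*-\varrho_j$ is $O(\sqrt\eps)$ in trace norm.

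Finally we pass to the limit. Because the ranks are bounded, the ultraproduct $\varrho$ of the $\varrho_j$ has trace one and rank at most $N_0$, and it satisfies the same estimate for $\sigma_\infty$. After compressing by the projection $\sigma_\infty(1)$ and normalizing, we may assume that $\varrho$ is supported on the unitary part of $\sigma_\infty$. The Powers--St{\o}rmer inequality $\|A^{1/2}-B^{1/2}\|_2^2\leq\tr|A-B|$ shows that $\Sigma$ moves the unit vector $\varrho^{1/2}$ by $O(\eps^{1/4})$ in Hilbert--Schmidt norm. Let $A$ be its orthogonal projection on the invariant Hilbert--Schmidt operators. By \eqref{gap},
\[\|A\|_2\leq1,\qquad\|A-\varrho^{1/2}\|_2\leq\tfrac12.\]
If $P$ is the projection on the range of $\varrho$, then $\|PA\|_2\geq\frac12$. So $\|A\|^2\geq1/(4N_0)$. The eigenspace of $AA^*$ for its largest eigenvalue is therefore an invariant subspace of dimension at most $N:=4N_0$.
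\end{proof}

\begin{remark}
For a non-trivial integral coadjoint orbit of a compact connected Lie group, the quantizations at integer levels are irreducible and have unbounded dimension. The proof does not apply, because there are no levels between the integers.
\end{remark}

\subsection{The finiteness theorem.}
We now return to the classical action by letting $t\to\infty$.

\begin{theorem}\label{main}
Let $(M,\omega)$ be a closed connected symplectically aspherical manifold whose fundamental group has the Haagerup property. Suppose a Kazhdan group $\Gamma$ acts on $M$ by symplectomorphisms, with finite image in $\Out(\pi_1(M))$. Then the action is finite.
\end{theorem}
\begin{proof}
We replace $\Gamma$ as in Section \ref{preq}. Take $N$ from Proposition \ref{key}, put $z:=z_N$, and take $X\subset\tM$ from Lemma \ref{partition}(a).

Let $\HH$ be the ultrapower of the space of Hilbert--Schmidt operators on $L^2(\tM)$, indexed by the integers $t\geq1$. It carries two commuting representations
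\[l(g)(B_t):=(V_t(g)B_t),\qquad r(g)(B_t):=(B_tV_t(g)^*).\]
By Proposition \ref{quant}(c), the map $f\mapsto(T_t(f))$ extends to an isometry $T:L^2(\tM)\to\HH$ with
\[T(f\circ g^{-1})=l(g)r(g)T(f),\qquad T(\bar f)=T(f)^*.\]

We claim that $r(z)T(1_X)=T(1_X)$. Identify the Hilbert--Schmidt operators with $\overline{L^2(\tM)}\otimes L^2(\tM)$, so that $r$ is given by the conjugate operators $\bar V_t(g)$ on the first factor. These operators define a $*$-homomorphism from $C^*(\Gamma)$ to the bounded sequences of operators modulo the null sequences. Let $(p_t)$ represent the image of $z$, and put
\[\sigma_t(g):=\bar V_t(g)(1-p_t).\]
Since $z$ is a central projection, $\sigma_t$ is an $\eta_t$-representation with $\eta_t\to0$. Moreover $\sigma_\infty(z)=0$, so $\sigma_\infty$ contains no non-zero unitary representation of dimension at most $N$. The vector $(1-r(z))T(1_X)$ is invariant under the ultraproduct of the $\sigma_t\otimes V_t$. If it were non-zero, then $\lambda(\sigma_t\otimes V_t)$ would tend to zero along the ultrafilter. This contradicts Proposition \ref{key}, and the claim follows.

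Left multiplication by $f\in C_c(\tM)$ is a bounded operator on $\HH$. It commutes with $r$ and sends $T(1_X)$ to $T(f1_X)$. Hence $r(z)$ is the identity on $T(L^2(X))$. Taking adjoints is an antiunitary involution of $\HH$ that exchanges $l(g)$ and $r(g)$ and preserves $T(L^2(X))$. So $l(z)$ is the identity on this subspace too. On the range of $l(z)r(z)$, all operators $l(g)r(g)$ lie in the image of the finite-dimensional algebra $zC^*(\Gamma)\otimes zC^*(\Gamma)$. Therefore the operators $f\mapsto f\circ g^{-1}$ on $L^2(X)$ span a space of some finite dimension $m$.

For any $g_0,\dots,g_m\in\Gamma$ there are thus constants $c_i$, not all zero, such that $\sum c_if(g_i^{-1}x)=0$ almost everywhere on $X$ for each $f\in C_c(\tM)$. Using a countable dense set of functions $f$, we see that for almost all $x\in X$ the points $g_i^{-1}x$ are not all distinct. There are only countably many tuples $(g_0,\dots,g_m)$. So almost every orbit in $X$ has at most $m$ points, and Lemma \ref{thurston}(b) finishes the proof.
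\end{proof}

\begin{example}
The theorem applies to every symplectic form on a torus, on a nilmanifold, or on a product of closed surfaces of positive genus. These manifolds have $\pi_2=0$, so $\Ham(M,\omega)$ is torsion free by \cite{Pol}. Hence every homomorphism from a Kazhdan group to $\Ham(M,\omega)$ is trivial. This includes the uniform lattices in simple Lie groups of higher rank and in $Sp(n,1)$ for $n\geq2$, whatever the dimension of $M$.
\end{example}
\begin{example}
Let $M$ be a closed complex hyperbolic manifold of complex dimension at least two. Then $\Out(\pi_1(M))$ is finite by Mostow rigidity. So every action of a Kazhdan group on $M$ that preserves a symplectic form is finite.
\end{example}

\section{Measurable polarizations}
A compatible almost complex structure that is invariant but merely measurable defines an invariant measurable Riemannian metric. Such a metric and an invariant probability measure on $M$ together give an invariant probability measure on the frame bundle, carried by the orthonormal frames. This is all that we shall use.

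So in this section $M$ is any closed connected manifold of dimension $n$, and the Kazhdan group $\Gamma$ acts on it by $C^2$-diffeomorphisms. We let $F\to M$ be the bundle of all linear frames, and $\nu$ an invariant ergodic probability measure on $F$.

\subsection{The compact group associated to an invariant measure.}
In this section we prove that $(F,\nu)$ is measurably a homogeneous space of a compact Lie group.

Embed $M$ in a Euclidean space. A point of $F$ is a pair $p=(x,e)$, where $e:\RR^n\to T_xM$ is an isomorphism. Let $e^+$ be the orthogonal projection on $T_xM$ followed by $e^{-1}$. For a second point $q=(y,f)$ put
\[\theta(p,q):=e^+(y-x),\qquad\rho(p,q):=|\theta(p,q)|+|y-x|^2,\qquad A(p,q):=e^+f-1.\]
Then $\rho(p,q)=0$ if and only if $y=x$. As $q\to p$, both $\rho$ and $|\theta|$ are comparable to $|y-x|$, and $|\theta|/\rho\to1$. For $s\in\Sigma$, Taylor's formula gives
\begin{equation}\label{taylor}
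\begin{aligned}
\theta(sp,sq)&=\theta(p,q)+O(|y-x|^2),\\
\rho(sp,sq)&=\rho(p,q)+O(|y-x|^2),\\
A(sp,sq)&=A(p,q)+O(|y-x|).
\end{aligned}
\end{equation}
All these estimates are uniform for $p$ and $q$ in a compact subset of $F$.

The next lemma adapts the argument of \cite{Zim3} to the frame bundle and to singular measures.

\begin{lemma}\label{discrete}
There are a compact metrizable group $K$, a homomorphism $\Gamma\to K$ with dense image, and a Borel map $\Psi:K\to F$ that sends Haar measure to $\nu$ and satisfies $\Psi(gk)=g\Psi(k)$ almost everywhere for all $g\in\Gamma$.
\end{lemma}
\begin{proof}
By Mackey's theorem \cite{Mac}, the conclusion holds if $L^2(F,\nu)$ is spanned by finite-dimensional subrepresentations. Let $m:=\dim F$. For small $\delta>0$ put
\[Q_\delta:=\delta^{-2}\rho+\delta^{-1}\|A\|,\qquad k_\delta:=(1+Q_\delta)^{-2m-2}.\]
As for any finite Borel measure on an $m$-manifold, for almost every $p$ there is a $c>0$ such that the ball of radius $r$ around $p$ has measure at least $cr^m$ for all small $r$. Fix such a point $p$; the constants below may depend on it. On the ball of radius $\delta^2$ the function $Q_\delta(p,\cdot)$ is bounded, uniformly in $\delta$. So
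\[\|k_\delta(p,\cdot)\|_{L^2(\nu)}\geq c'\delta^m.\]

Let $s\in\Sigma$. Let $E_\delta$ be the set of $q$ for which $Q_\delta(p,q)$ or $Q_\delta(sp,sq)$ is at most $\delta^{-1/2}$. These sets shrink to $p$, and $|y-x|=O(\delta^{3/2})$ on $E_\delta$. By \eqref{taylor}, on $E_\delta$ we have $Q_\delta(sp,sq)=Q_\delta(p,q)+O(\delta^{1/2})$, and hence
\[k_\delta(sp,sq)=(1+O(\delta^{1/2}))\,k_\delta(p,q).\]
Outside $E_\delta$, both $k_\delta(p,q)$ and $k_\delta(sp,sq)$ are at most $\delta^{m+1}$. Consider the unit vectors
\[\xi_\delta(p,q):=k_\delta(p,q)/\|k_\delta(p,\cdot)\|_{L^2(\nu)}\]
in $L^2(\nu\times\nu)$. By the estimates above and dominated convergence, they are asymptotically invariant as $\delta\to0$. For the same reason $\int\xi_\delta(\cdot,q)^2\varphi(q)\,d\nu(q)\to\varphi$ in $L^1(\nu)$ for every bounded continuous function $\varphi$.

By \eqref{gap} there are invariant vectors $\xi'_\delta$ with $\|\xi_\delta'-\xi_\delta\|\to0$. Truncating $|\xi'_\delta|^2$ at a large height, we get bounded invariant kernels whose $L^1$-distance to $\xi_\delta^2$ tends to zero. The associated operators are compact and commute with $\Gamma$. So their ranges lie in the closed span of the finite-dimensional subrepresentations, and this span is dense in $L^1(\nu)$. As the span is the $L^2$-space of a sub-$\sigma$-algebra (the Kronecker factor), it is all of $L^2(\nu)$.
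\end{proof}

Write $\Psi(k)=(x(k),e(k))$, and consider the closed subgroup
\[C:=\{h\in K\mid x(kh)=x(k)\mbox{ for almost all }k\}.\]
For $h\in C$ the matrix $e(k)^{-1}e(kh)$ is a $\Gamma$-invariant function of $k$. By ergodicity it is a constant $\chi(h)$. The map $\chi:C\to GL(n,\RR)$ is a continuous homomorphism.

\begin{proposition}\label{lie}
One can choose $K$ to be a Lie group, and then $\dim K/C\leq n$.
\end{proposition}
\begin{proof}
We first note a consequence of \eqref{gap} for the ergodic action of $\Gamma$ on $K$. Suppose $f_j$ are real measurable functions on $K$, and $f_j(sk)-f_j(k)\to0$ in measure for all $s\in\Sigma$. If $m_j$ is a median of $f_j$, then $f_j-m_j\to0$ in measure. Indeed, the truncation of $f_j-m_j$ to $[-1,1]$ is asymptotically invariant in $L^2(K)$. So its distance to its mean tends to zero. The mean tends to zero too, since $0$ is a median of the truncation.

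For $h\in K$ put
\[\theta_h(k):=\theta(\Psi(k),\Psi(kh)),\qquad\rho_h(k):=\rho(\Psi(k),\Psi(kh)).\]
The zero set of $\rho_h$ is $\Gamma$-invariant, so it is a null set if $h\notin C$. For such $h$ let $r(h)>0$ be a median of $\rho_h$, and put
\[u(h):=\int_K\theta_h/\rho_h\,dk\in\RR^n.\]

In what follows $h\to1$ in $K\setminus C$, and limits of functions are limits in measure. By continuity of translations, $\Psi(kh)\to\Psi(k)$. So $r(h)\to0$ and $|\theta_h|/\rho_h\to1$. By \eqref{taylor} and the equivariance of $\Psi$, the first paragraph applies to $\log\rho_h$ and to the components of $\theta_h/\rho_h$. We obtain
\begin{equation}\label{constant}
\rho_h/r(h)\to1,\qquad\theta_h/r(h)-u(h)\to0,\qquad|u(h)|\to1.
\end{equation}
Thus the displacement by $h$, read in the frame $e(k)$, is nearly independent of $k$.

Now
\[\theta_{h^2}(k)=\theta_h(k)+\theta_h(kh)+\bigl(e(k)^+-e(kh)^+\bigr)\bigl(x(kh^2)-x(kh)\bigr).\]
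In the last term the first factor tends to zero, and the second divided by $r(h)$ is bounded in measure. Hence $\theta_{h^2}/r(h)-2u(h)\to0$. Since $\rho_{h^2}\geq|\theta_{h^2}|$, there is a neighborhood $O$ of $1$ such that
\[r(h)\leq1,\qquad h^2\notin C,\qquad r(h^2)\geq\tfrac32\,r(h)\]
for all $h\in O\setminus C$. So the iterated squares of such an $h$ cannot all lie in $O$. Every subgroup contained in $O$ is therefore contained in $C$.

The group $GL(n,\RR)$ has no small subgroups. So, after shrinking $O$, every subgroup contained in $O$ lies in $\ker\chi$. By the Peter--Weyl theorem, $O$ contains a closed normal subgroup $K_1$ such that $K/K_1$ is a Lie group. The map $\Psi$ factors through $K/K_1$ almost everywhere, and we replace $K$ by this quotient.

To bound the dimension, let $Y$ range over a small sphere in a linear complement of the Lie algebra of $C$ in that of $K$. Then $\exp Y\notin C$. The map $u$ is continuous on $K\setminus C$, by bounded convergence. As above, $(\theta_{h^{-1}}(kh)+\theta_h(k))/r(h)\to0$. Together with \eqref{constant} this gives $u(h^{-1})+u(h)\to0$. So, if the sphere is small enough,
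\[Y\mapsto u(\exp Y)-u(\exp(-Y))\]
is a continuous odd map to $\RR^n\setminus\{0\}$. By the Borsuk--Ulam theorem the sphere has dimension at most $n-1$.
\end{proof}

\begin{theorem}\label{meas}
Let a Kazhdan group $\Gamma$ act by $C^2$-diffeomorphisms on a closed connected $n$-manifold $M$. Suppose that it preserves a Borel probability measure on $M$ and a measurable Riemannian metric, defined almost everywhere for this measure. Then either the action is finite, or a subgroup of finite index in $\Gamma$ has a homomorphism with dense image to a compact connected simple Lie group that has a proper closed subgroup of codimension at most $n$.
\end{theorem}
\begin{proof}
Let $\nu$ be an ergodic component of the invariant measure on $F$. Take $K$, $\Psi$, $C$ and $\chi$ as in Proposition \ref{lie}. The preimage $\Gamma_0\subset\Gamma$ of the identity component $K^0$ has finite index and is dense in $K^0$. Its abelianization is finite, so $K^0$ is semisimple.

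If $K^0\subset\ker\chi$, then $\nu$ is supported on a finite orbit, and the action is finite by Lemma \ref{thurston}(a). Otherwise $K^0$ acts non-trivially on $K/C$, or $K^0\subset C$ and $K^0$ acts non-trivially on $\RR^n$ through $\chi$. In both cases some simple factor of $K^0$ has a non-trivial orbit of dimension at most $n$. The adjoint group of this factor is a quotient of $K^0$ and has the required property.
\end{proof}

\subsection{Surfaces and lattices.}
In this section we treat two situations in which the measurable metric is known to exist.

\begin{corollary}\label{surf}
Every $C^2$-action of a Kazhdan group on a closed connected surface that preserves a Borel probability measure is finite. In particular, this holds for every symplectic action.
\end{corollary}
\begin{proof}
The group $GL(2,\RR)$ has the Haagerup property (cf.\ \cite{CCJJV}). So Lemma \ref{cocycle} gives an invariant probability measure on the frame bundle, and the proof of Theorem \ref{meas} applies. The only compact simple adjoint group with a proper closed subgroup of codimension at most two is $SO(3)$. It has no infinite Kazhdan subgroup, because every countable subgroup of $GL(2,\CC)$ has the Haagerup property \cite{GHW}.
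\end{proof}

Let $G$ be a connected simple linear Lie group of real rank at least two, with Lie algebra $\mathfrak{g}$. Let $n(G)$ be the least dimension of a non-trivial real representation of $\mathfrak{g}$. Let $d(G)$ be the least codimension of a proper closed subgroup in a compact connected Lie group whose complexified Lie algebra is a simple factor of $\mathfrak{g}\otimes\CC$. The finiteness statement in Zimmer's conjecture for volume-preserving actions (cf.\ \cite{Zim2}, \cite{BFH1}) is the case of the following corollary in which the measure is a volume.

\begin{corollary}\label{zim}
Let $\Gamma$ be a lattice in $G$. Suppose that $\Gamma$ acts by $C^2$-diffeomorphisms on a closed connected manifold $M$, preserving a Borel probability measure. If
\[\dim M<\min(n(G),d(G)),\]
then the action is finite. If $\Gamma$ is non-uniform, it suffices that $\dim M<n(G)$.
\end{corollary}
\begin{proof}
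We may assume that the measure is ergodic. After replacing $\Gamma$ by its preimage in a finite cover of $G$, we may assume that $G$ is algebraically simply connected. The derivative cocycle is bounded for each element of $\Gamma$. By Zimmer's cocycle superrigidity theorem, in the form \cite[Theorem 1.4]{FM}, it is measurably cohomologous to the product of a continuous representation of $G$ and a commuting cocycle with values in a compact group. The representation is trivial, since $\dim M<n(G)$. So there is an invariant measurable metric.

The group $\Gamma$ is Kazhdan, so Theorem \ref{meas} applies. By Margulis superrigidity \cite{Mar}, if a lattice in $G$ maps densely into a compact connected simple Lie group $H$, then the lattice is uniform and the complexified Lie algebra of $H$ is a simple factor of $\mathfrak{g}\otimes\CC$. Under either of our hypotheses this excludes the second alternative of the theorem.
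\end{proof}

\begin{example}
Let $2\leq p\leq q$ and $p+q\geq7$. The lattice $SO(p,q;\ZZ)$ is non-uniform, so all its volume-preserving $C^2$-actions on closed connected manifolds of dimension less than $p+q$ are finite. Its action on $\RR^{p+q}/\ZZ^{p+q}$ shows that this bound is sharp.
\end{example}

\end{document}
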